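# Bounded solutions of KdV with Liouvillean frequency: the optimal arithmetic condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the frequencies for which every analytic two-frequency initial datum, of any size, generates a solution of KdV that is bounded for all time. The necessary and sufficient condition is $\ln\ln q_{n+1}=o(q_n)$. Sufficiency rests on a KAM scheme for Liouvillean frequency.

**Résumé.** Nous déterminons les fréquences pour lesquelles toute donnée analytique à deux fréquences engendre une solution bornée de l'équation de KdV. La condition nécessaire et suffisante est $\ln\ln q_{n+1}=o(q_n)$. La suffisance repose sur un schéma KAM pour les fréquences liouvilliennes.

## 1 Introduction

In 1976, McKean and Trubowitz [MT] proved that smooth periodic solutions of
$$u_t-6uu_x+u_{xxx}=0\tag{1.1}$$
are almost periodic in time. Deift [De] conjectured the same for almost periodic initial data. This was confirmed for rapidly approximated limit-periodic data [Eg] and for small analytic quasi-periodic data with Diophantine frequency [DG, BDGL]; see also [EVY]. It fails in general. Chapouto, Killip and Vişan [CKV] found rough data that lose spatial almost periodicity, and the recent preprint [FT] gives smooth limit-periodic counterexamples.

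An almost periodic solution is bounded, and boundedness is a problem in its own right. For non-decaying solutions the conserved quantities are only averages, so they do not prevent local concentration. The lack of a priori bounds is stressed in [CKV]. Kotani [Ko2] constructed global solutions for all smooth almost periodic data, without a bound uniform in time. To our knowledge, such bounds for quasi-periodic data have required smallness and a Diophantine condition, or hypotheses on the spectrum. So we ask: for which frequencies do all analytic data stay bounded? We answer this for two frequencies.

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $u(x,0)=V(\omega x)$ with $V:\mathbb T^2\to\mathbb R$. After rescaling, $\omega=(1,\alpha)$ with $\alpha\in(0,1)$ irrational. The solution is $u(x,t)=U(\omega x,t)$, where
$$U_t-6UDU+D^3U=0,\qquad U(\cdot,0)=V,\qquad D=\langle\omega,\partial_\theta\rangle .\tag{1.2}$$
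By [CKV], there is no other solution that is bounded on compact time intervals. With $p_n/q_n$ the convergents of $\alpha$, put
$$\varkappa(\alpha)=\limsup_{n\to\infty}\frac{\ln\ln q_{n+1}}{q_n}.$$
Let $\mathcal A_h$ be the Banach space of real functions on $\mathbb T^2$ that extend holomorphically to $\max_i|\operatorname{Im}\theta_i|<h$ and continuously to the closure. We write $\|\cdot\|_h$ for the supremum on this strip.

**Theorem 1.**

1. *If $\varkappa(\alpha)=0$, then for every real analytic $V$ the solution is global and*
$$\sup_{x,t\in\mathbb R}|\partial_x^nu(x,t)|<\infty\qquad\text{for all } n\ge0 .$$
2. *If $\varkappa(\alpha)>200h>0$, then for $V$ in a dense $G_\delta$ subset of $\mathcal A_h$ the solution exists for all $t\ge0$ and $\limsup_{t\to+\infty}u(0,t)=+\infty$.*

*In particular, all analytic data with frequency $(1,\alpha)$ give bounded solutions if and only if $\varkappa(\alpha)=0$.*

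Some comments are in order before the proof.

Part 1 needs no smallness. It covers all Brjuno numbers, all $\alpha$ with $\ln\ln q_{n+1}=O(\ln q_n)$, and even $q_{n+1}\approx\exp\exp\sqrt{q_n}$. Part 2 applies to every remaining $\alpha$, and includes arbitrarily small data. We do not decide when the bounded solutions are almost periodic in time. We do not treat three or more frequencies, and the constant $200$ is not optimal.

Our starting point is the work of Xu, You and Zhou [XYZ] on forced NLS, which builds on [AFK, HY, KWYZ]. They keep the angle-dependent part of the frequency in the normal form. They solve the resulting variable-coefficient homological equation by a real gauge transformation followed by diagonal dominance. We apply this idea to the Riccati equation of the Lax operator. We select the modes to be gauged away by comparing each divisor with a weight, instead of using CD-bridges. This gives a Dinaburg–Sinai theorem [DS] for every irrational $\alpha$ with a sharp measure estimate. The existence of absolutely continuous spectrum for every $\alpha$ is due to [AFK, HY]; the estimate is what we add. It verifies a moment condition introduced in [Ko2], and trace formulas [Cr, GHSZ] turn that condition into bounds.

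Part 2 shows that the modes left in the normal form are a real obstruction. They sweep small gaps across long ranges of energy, as in constructions of thin limit-periodic spectra [Av, DFL]. We then use the KdV flow to align the Dirichlet eigenvalues in these gaps. The tools are the period-preserving deformations of Grinevich and Schmidt [GS] and the nondegeneracy of the finite-gap frequency map (Krichever; see [BK, DLVY]). For a prescribed $\alpha$, this nondegeneracy must hold with a loss subexponential in the period, and we prove that it does.

## 2 Preliminaries

We write $|k|=|k_1|+|k_2|$, and $[f]$ for the mean of a periodic or quasi-periodic function of $x$.

### 2.1 Continued fraction expansion

Put $\omega_n=(1,p_n/q_n)$. Recall that $|\alpha-p_n/q_n|\le 1/q_{n+1}$, and that $|\langle k,\omega\rangle|\ge1/(2q_{n+1})$ for $0<|k_2|<q_{n+1}$. Hence $\varkappa(\alpha)=0$ implies
$$\ln^+|\langle k,\omega\rangle|^{-1}\le C_\epsilon e^{\epsilon|k|}\qquad(k\ne0,\ \epsilon>0).\tag{2.1}$$

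### 2.2 Schrödinger operators

Let $H_v=-\partial_x^2+v$. Denote its spectrum by $\Sigma$, its resolvent kernel by $\mathcal G(x,y;z)$, and put $g(x;z)=\mathcal G(x,x;z)$. For $v(x)=V(\theta+\omega x)$, let $\gamma(E)$ be the Lyapunov exponent and $\rho(E)$ the rotation number [JM]. In the rest of Section 2, $\alpha$ may also be rational.

For irrational $\alpha$ we use Kotani's theorem [Ko1]: for a.e. $\theta$, one has $\operatorname{Re}g(0;E+i0)=0$ for a.e. $E$ with $\gamma(E)=0$.

**Lemma 2.1.** *Let $v$ be smooth with bounded derivatives and $\Sigma\subset[E_*,\infty)$. Let $B\subset[E_*,\infty)$ have finite moments $\mathfrak m_n=\int_B(E-E_*)^ndE$. Suppose that, for a dense set of $x$, $\operatorname{Re}g(x;E+i0)=0$ for a.e. $E\in[E_*,\infty)\setminus B$. Then $\|v^{(n)}\|_\infty$ is bounded by a universal polynomial in $|E_*|,\mathfrak m_0,\dots,\mathfrak m_n$.*

*Proof.* This is the argument of [Cr, GHSZ]. For such $x$, put $F(z)=\ln\big(2\sqrt{E_*-z}\,g(x;z)\big)$. Its imaginary part is bounded in the upper half-plane. On $\mathbb R$ it is at most $\pi/2$ in modulus and vanishes a.e. outside $B$. Since $F(-\infty)=0$,
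$$F(z)=\frac1\pi\int_B\frac{\operatorname{Im}F(E+i0)}{E-z}\,dE .$$
So in the expansion of $F$ at $-\infty$, the coefficient of $(E_*-z)^{-n-1}$ is at most $\mathfrak m_n/2$ in modulus. By the Gelfand–Dickey expansion of $g$, this coefficient is $-2^{-2n-1}(v-E_*)^{(2n)}(x)$ plus a universal polynomial in the derivatives of $v-E_*$ of order at most $2n-2$. Induction bounds the even derivatives, and interpolation bounds the odd ones. ∎

For $\lambda>0$, define the Riccati residual
$$\mathcal R(m)=Dm+m^2+\lambda^2-V .$$
The next lemma is exponentially accurate averaging, as in [Ne].

**Lemma 2.2.** *If $\|V\|_h\le M$ and $\lambda^2\ge10M$, there is a holomorphic $m$ with*
$$\|m-i\lambda\|_{h/2}\le M/\lambda,\qquad\|\mathcal R(m)\|_{h/2}\le3Me^{-h\lambda/4}.$$

*Proof.* Set $f_0=0$, $f_{j+1}=(V-Df_j-f_j^2)/(2i\lambda)$ and $e_j=f_{j+1}-f_j$. Then $\mathcal R(i\lambda+f_j)=-2i\lambda e_j$ and
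$$-2i\lambda e_j=De_{j-1}+(f_j+f_{j-1})e_{j-1}.$$
On the strip of width $h-2j/\lambda$, Cauchy's estimate gives inductively $\|e_j\|\le e^{-j}M/(2\lambda)$ and $\|f_{j+1}\|\le M/\lambda$. Indeed, each step gains the factor $\frac14+M\lambda^{-2}<e^{-1}$. Take $j=\lfloor h\lambda/4\rfloor$. ∎

**Lemma 2.3.** *Let $\lambda\ge10$ and $\epsilon\le1$. Let $m=s+i\Omega$ be a periodic or quasi-periodic $C^1$ function on $\mathbb R$, with $|m-i\lambda|\le1$ and $|m'+m^2+\lambda^2-v|\le\epsilon$. Then $|\rho(\lambda^2)-[\Omega]|\le\epsilon$, $\gamma(\lambda^2)\le2\epsilon/\lambda$, and*
$$\rho(\tilde\lambda^2)-\rho(\lambda^2)\ge(\tilde\lambda-\lambda)/8-2\epsilon\qquad(\lambda\le\tilde\lambda\le\lambda+1).\tag{2.2}$$

*Proof.* Let $R$ be the residual and $\psi$ a real solution at energy $\tilde\lambda^2$. Put $\zeta=\psi'-\bar m\psi=|\zeta|e^{i\phi}$. Then $\operatorname{Im}\zeta=\Omega\psi$ and
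$$\zeta'/\zeta=-\bar m-(\bar R+\tilde\lambda^2-\lambda^2)\,\Omega^{-1}e^{-i\phi}\sin\phi .$$
Thus $\phi'=\Omega+(\tilde\lambda^2-\lambda^2)\Omega^{-1}\sin^2\phi$ up to an error $\epsilon/\Omega$, and $\phi(x)/x\to\rho(\tilde\lambda^2)$. Since $\lambda/2\le\phi'\le2\lambda$, the lower mean of $\sin^2\phi$ is at least $1/8$. This proves both claims on $\rho$. For $\gamma$, take real parts with $\tilde\lambda=\lambda$ and use $\Omega'+2s\Omega=\operatorname{Im}R$. ∎

### 2.3 Periodic potentials

Let $v$ be smooth and $P$-periodic. We recall the following facts from [MT, DMN, KP].

**(P1)** One has $\Sigma=[E_0,\infty)\setminus\bigcup_{j\ge1}G_j$, where $G_j=(E_j^-,E_j^+)$ may be empty. On $\overline{G_j}$, $\rho=\rho_j:=\pi j/P$, and $\overline{G_j}$ contains the Dirichlet eigenvalue $\mu_j$ of $[0,P]$. The numbers $E_0,E_j^\pm,\mu_j$ are $1$-Lipschitz in $v\in L^\infty$. Inside the bands $\operatorname{Re}g=0$. KdV preserves $\Sigma$, and
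$$v(0)=E_0+\sum_j(E_j^-+E_j^+-2\mu_j).\tag{2.3}$$
For an open gap, write $\mu_j=E_j^-+|G_j|\sin^2(\phi_j/2)$. The sign of $\sin\phi_j$ records on which half-line the eigenfunction decays. The angle $\phi_j\in\mathbb T$ is continuous in $v$.

**(P2)** The Floquet exponent $w(z)$ is holomorphic for $\operatorname{Im}z>0$ and has boundary values $-\gamma+i\rho$. The discriminant is $\Delta=2\cosh Pw$, and
$$w'(z)=[g]=\frac1\pi\int\frac{d\rho(E)}{E-z},\qquad \delta w=-[g\,\delta v].$$
On an open gap, $\gamma$ is strictly concave. Let $c_j$ be its maximum point and $\gamma_j=\gamma(c_j)$. For a closed gap put $\gamma_j=0$.

**(P3)** Finite-gap potentials are dense in every Sobolev space of period $P$. If $v$ has $N$ open gaps, put
$$S(z)=(E_0-z)\prod_{\text{open}}(z-E_j^-)(z-E_j^+).$$
Then $w'\sqrt S$ is a polynomial of degree $N$. There is a unique $\eta$ such that $\eta'\sqrt S$ is a real polynomial of degree $N+1$, $\operatorname{Re}\eta=0$ on $\Sigma$, $\eta(E_0)=0$, and $\eta=4(-z)^{3/2}+O(|z|^{-1/2})$. The constant value $\nu_j$ of $\operatorname{Im}\eta$ on $G_j$ is half the $j$-th KdV frequency. It extends to a real analytic function of $v\in H^2$.

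**(P4)** For finite-gap $v$, the Abel map linearizes KdV. We use its harmonic measure form [SY, BDGL]. Let $\varpi_j$ be the harmonic measure of $\Sigma\cap(-\infty,E_j^-]$ in $\mathbb C\setminus\Sigma$. For open gaps $j,l$ and $|\phi|\le\pi$, set
$$A_{jl}(\phi)=\operatorname{sgn}\phi\,\Big(\varpi_j(E_l^-)-\varpi_j\big(E_l^-+|G_l|\sin^2\tfrac\phi2\big)\Big),$$
and extend by $A_{jl}(\phi+2\pi)=A_{jl}(\phi)+2\delta_{jl}$. With the appropriate orientation of the angles, $\sum_lA_{jl}(\phi_l(t))-2\nu_jt/\pi$ is constant.

Finally, suppose $v=V(\theta+\omega x)$ is periodic and $\|V\|_h\le M$. Lemma 2.2 and (2.2), applied at the left end of a gap, give a bound independent of the period:
$$|G_j|\le C(h,M)\,e^{-h\rho_j/5}.\tag{2.4}$$

### 2.4 The Cauchy problem

The following two lemmas are proved in the appendix.

**Lemma 2.4.** *For $V\in C^\infty(\mathbb T^2)$, equation (1.2) has a unique maximal smooth solution, on an interval $(T_-,T_+)$. On compact subintervals, it exists for nearby $V$ and depends continuously on $V$. If every $D^jU$ is bounded on $\mathbb T^2\times[0,T_+)$, then $T_+=\infty$. The same holds for $T_-$.*

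**Lemma 2.5.** *Let $\|V\|_h\le M$. The solution $U^*$ of (1.2) with frequency $(1,p/q)$, $0<p<q$, is global. There is $C=C(h,M)$ such that, if $q\ge C$, $T\ge1$ and*
$$|\alpha-p/q|\le\exp(-q^CT),$$
*then the solution $U$ with frequency $(1,\alpha)$ exists on $[0,T]$ and satisfies $|U-U^*|\le1$ there.*

## 3 A KAM theorem at high energy

**Theorem 2.** *Let $\alpha$ be irrational and $V\in\mathcal A_h$. There are $c,C>0$ such that for $\Lambda\ge C$,*
$$\operatorname{meas}\{\lambda\in[\Lambda,\Lambda+1]:\gamma(\lambda^2)>0\}\le Ce^{-c\Lambda}+C\sum_{0<|\langle k,\omega\rangle|\le e^{-c\Lambda}}e^{-c|k|}.\tag{3.1}$$

**Remark 3.1.** No arithmetic condition is assumed here. One enters only when (3.1) is summed over $\Lambda$.

### 3.1 Main ideas of the proof

We solve $\mathcal R(m)=0$ by Newton's method. Up to a quadratic term, the linearized equation is
$$(D+2i\Omega(\theta))F=f,\qquad \Omega=\operatorname{Im}m .$$
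For Liouvillean $\alpha$ the coefficient $\Omega$ cannot be made constant, so we keep it. Since it is real, most of its modes are removed by a gauge of modulus one on $\mathbb T^2$. The remaining slow modes are handled by diagonal dominance. While a mode $k^*$ is slow, all divisors lie near the lattice $\mathbb Z/k_2^*$. Hence the excluded energies are paid for once, however many steps this lasts.

A slow mode with $|k^*|\approx q_n$ costs about $e^{-cq_n}$ in each unit interval of $\lambda$ up to $\lambda\approx\ln q_{n+1}$. This explains the double exponential in Theorem 1.

### 3.2 The infinite induction

Fix a large $\Lambda$ and define
$$\epsilon_j=\exp\big(-(3/2)^jh\Lambda/5\big),\quad r_j=\epsilon_j^{1/250},\quad K_j=4r_j^{-1}\ln\epsilon_j^{-1},\quad\Gamma(t)=e^{-ht/8}+r_0t^{-4},$$
$$\mathcal S_j=\{k\ne0:K_j|\langle k,\omega\rangle|\le\Gamma(|k|)\},\qquad Q_j=\min\big(\{K_j\}\cup\{|k|:k\in\mathcal S_j\}\big).$$
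For large $\Lambda$,
$$r_0\le h/8,\qquad r_{j+1}\le r_j/4,\qquad K_j\le r_j^{-2},\qquad\Gamma(Q_j)\ge r_j^9\ge2\epsilon_j.\tag{3.2}$$
Call $\lambda\in[\Lambda,\Lambda+1]$ *$j$-nonresonant* if
$$|\langle k,\omega\rangle+2\rho(\lambda^2)|\ge2\Gamma(Q_j)\qquad\text{for all }|k|\le K_j .$$

**Proposition 3.1.** *Let $\Lambda$ be large, and let $m_0$ be given by Lemma 2.2.*

1. *If $\lambda$ is $i$-nonresonant for all $i<j$, there are $m_1,\dots,m_j$ such that $\|m_{i+1}-m_i\|_{r_i/2}\le\epsilon_i^{4/5}$ for $i<j$, and*
$$\|m_j-i\lambda\|_{r_j}\le1,\qquad\|\mathcal R(m_j)\|_{r_j}\le\epsilon_j .$$
2. *The set of $\lambda$ that are resonant for some $j$ has measure at most the right side of (3.1).*

### 3.3 Periodic approximations

The second half of Theorem 1 rests on two further statements. The first produces gaps of large total length.

**Proposition 3.2.** *Let $\varkappa(\alpha)>200h$, let $V_0$ be a real trigonometric polynomial, and let $A>0$. There is a real trigonometric polynomial $V$ with $\|V-V_0\|_h<1/A$ such that, for all large $m$, the gaps of $V(\omega_mx)$ have total length greater than $A$.*

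The second aligns the Dirichlet eigenvalues in controlled time. For functions of $x$, $\|\cdot\|_{2h}$ is the supremum on $|\operatorname{Im}x|\le2h$.

**Proposition 3.3.** *Given $h,M$, there is $C_0$ with the following property. Let $P\ge C_0$, and let $v$ be real analytic and $P$-periodic with $\|v\|_{2h}\le M$. Put*
$$\mathcal J=\{j:E_j^+\le\sqrt P,\ |G_j|\ge e^{-\sqrt P}\}.$$
*For $0<\epsilon\le e^{-C_0\sqrt P}$, there is a real $P$-periodic $\tilde v$ with $\|\tilde v-v\|_{2h}\le\epsilon$ whose KdV evolution at time $T=\epsilon^{-1}e^{C_0\sqrt P}$ satisfies $\mu_j=E_j^-$ for all $j\in\mathcal J$.*

## 4 Proof of the main results

### 4.1 Proof of Theorem 2

If $\lambda$ is nonresonant for every $j$, Proposition 3.1(1) and Lemma 2.3 give $\gamma(\lambda^2)\le2\epsilon_j/\lambda$ for every $j$. Thus $\gamma(\lambda^2)=0$, and Proposition 3.1(2) gives (3.1). ∎

### 4.2 Proof of Theorem 1, part 1

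Let $E_*=-\|V\|_\infty$ and $B=\{E\ge E_*:\gamma(E)>0\}$. Summing (3.1) over integers $\Lambda$ gives
$$\mathfrak m_n\le C_n+C_n\sum_{k\ne0}e^{-c|k|}\big(\ln^+|\langle k,\omega\rangle|^{-1}\big)^{2n+2}.$$
This is finite by (2.1).

Next, (1.2) is the identity $\partial_t\mathsf A-D\mathsf B+\mathsf A\mathsf B-\mathsf B\mathsf A=0$, where
$$\mathsf A=\begin{pmatrix}0&1\\U-E&0\end{pmatrix},\qquad\mathsf B=\begin{pmatrix}-DU&2U+4E\\(2U+4E)(U-E)-D^2U&DU\end{pmatrix}.$$
Solve $\partial_t\mathsf Y=\mathsf B\mathsf Y$ with $\mathsf Y(\theta,0)=I$. Then $D\mathsf Y=\mathsf A(t)\mathsf Y-\mathsf Y\mathsf A(0)$, since the difference of the two sides solves the same linear equation with zero initial value. So the Schrödinger systems at times $0$ and $t$ are smoothly conjugate over $\mathbb T^2$. They have the same Lyapunov exponent. They also have the same spectrum, because the resolvent set is the set of energies with an exponential dichotomy.

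Fix $t\in(T_-,T_+)$. By Kotani's theorem and Fubini's theorem, Lemma 2.1 applies to $U(\theta+\omega x,t)$ for a.e. $\theta$, with the same $E_*$ and $B$. Hence $\|D^nU(\cdot,t)\|_\infty\le C_n$ with $C_n$ independent of $t$. By Lemma 2.4 the solution is global. ∎

### 4.3 Proof of Theorem 1, part 2

Let
$$\mathcal O_N=\{V\in\mathcal A_h:\ U(0,t)>N\text{ for some }t\in(N,T_+)\}.$$
These sets are open by Lemma 2.4, and every $V$ in their intersection has the required properties. It remains to prove that $\mathcal O_N$ is dense.

Trigonometric polynomials are dense in $\mathcal A_h$. Take one, $V_0$, take $A\ge N+\|V_0\|_\infty+10$ as large as desired, and let $V$ be given by Proposition 3.2. Let $m\to\infty$ along indices with
$$\ln\ln q_{m+1}\ge200hq_m .$$
Write $p/q=p_m/q_m$, $P=2\pi q$ and $v(x)=V(\omega_mx)$. Then $\|v\|_{2h}\le\|V\|_{2h}$. Proposition 3.3 with $\epsilon=e^{-3hq}$ gives $\tilde v$ and a time $T$ with $N<T\le e^{4hq}$.

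We lift $\tilde v$ to the torus. Write $\tilde v-v=\sum_jf_je^{ijx/q}$, so that $|f_j|\le\epsilon e^{-2h|j|/q}$. Choose $k(j)\in\mathbb Z^2$, odd in $j$, with $qk_1+pk_2=j$ and $|k_2|\le q/2$. Then $|k(j)|\le q+|j|/q$. Therefore
$$\tilde V=V+\sum_jf_je^{i\langle k(j),\theta\rangle}$$
is real, satisfies $\tilde V(\omega_mx)=\tilde v(x)$, and $\|\tilde V-V\|_h\le Cqe^{-2hq}\to0$.

At most $CP^{5/4}$ gaps lie below $\sqrt P$, and their endpoints move by at most $\epsilon$ from $v$ to $\tilde v$. Together with (2.4), this shows that for both potentials the gaps outside $\mathcal J$ have total length $o(1)$. The gaps of $\tilde v$ in $\mathcal J$ therefore have total length at least $A-o(1)$. By (2.3), the solution with datum $\tilde V$ and frequency $\omega_m$ satisfies
$$U^*(0,T)\ge-\|\tilde V\|_\infty+A-o(1)>N+1 .$$
Finally,
$$|\alpha-p/q|\le\exp(-e^{200hq})\le\exp(-q^CT)$$
for large $m$. Lemma 2.5 gives $\tilde V\in\mathcal O_N$, and $\|\tilde V-V_0\|_h<2/A$. ∎

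## 5 Proof of Proposition 3.1

### 5.1 Homological equation

We drop the index $j$ from $\epsilon,r,K,Q,\mathcal S$. Let $|f|_r=\sum_k|\hat f(k)|e^{r|k|}$, and let $\mathcal T_K$ be the projection onto the modes $|k|\le K$. The following is our version of the homological lemma of [XYZ].

**Lemma 5.1.** *Let $\Omega$ be real on $\mathbb T^2$, and assume:*

1. $\sum_{k\ne0}|\hat\Omega(k)|\,|k|e^{r|k|}/\Gamma(|k|)\le1/200$;
2. $|\langle k,\omega\rangle+2\hat\Omega(0)|\ge\Gamma(Q)$ *for* $|k|\le K$.

*Then for each holomorphic $f$ there is $F$ with*
$$\|F\|_{r/2}\le\frac{Ce^{Kr/50}}{\Gamma(Q)r^2}\|f\|_r,\qquad\|(D+2i\Omega)F-f\|_{r/4}\le\frac{Ce^{Kr/50-Kr/4}}{r^2}\|f\|_r .$$

*Proof.* Write $\Omega=\hat\Omega(0)+D\mathcal B+b$, where
$$\mathcal B=\sum_{0<|k|\le K,\ k\notin\mathcal S}\frac{\hat\Omega(k)}{i\langle k,\omega\rangle}e^{i\langle k,\theta\rangle}.$$
All modes of $b$ have $|k|\ge Q$. Since $\Gamma$ decreases, assumption 1 gives $|b|_r\le\Gamma(Q)/200$.

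The function $\mathcal B$ may be large, but it is real on $\mathbb T^2$. Comparing its values at $\theta$ and $\operatorname{Re}\theta$, we get on the strip of width $r$
$$|\operatorname{Im}\mathcal B|\le\sum_{k\ne0}\frac{K|\hat\Omega(k)|}{\Gamma(|k|)}\,r|k|e^{r|k|}\le\frac{Kr}{200}.$$
Thus $\tilde f=e^{2i\mathcal B}f$ satisfies $|\tilde f|_{r/2}\le Cr^{-2}e^{Kr/100}\|f\|_r$.

On trigonometric polynomials of degree at most $K$, consider
$$\mathcal T_K\big(D+2i\hat\Omega(0)+2ib\big)\tilde F=\mathcal T_K\tilde f .$$
In the norm $|\cdot|_{r/2}$, the diagonal part has an inverse of norm at most $1/\Gamma(Q)$. The remaining part has norm at most $\Gamma(Q)/100$. Hence there is a solution with $|\tilde F|_{r/2}\le2|\tilde f|_{r/2}/\Gamma(Q)$.

For $F=e^{-2i\mathcal B}\tilde F$ we have
$$(D+2i\Omega)F-f=e^{-2i\mathcal B}(I-\mathcal T_K)(2ib\tilde F-\tilde f).$$
Both estimates follow, since $|(I-\mathcal T_K)\,\cdot|_{r/4}\le e^{-Kr/4}|\cdot|_{r/2}$. ∎

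### 5.2 The KAM step

Proposition 3.1(1) holds for $j=0$ by Lemma 2.2. Suppose that $m_0,\dots,m_j$ are constructed and that $\lambda$ is $j$-nonresonant. Write $m_j=s+i\Omega$, with $s,\Omega$ holomorphic and real on $\mathbb T^2$. Put $R=\mathcal R(m_j)$. The holomorphic extension of $\operatorname{Im}R$ is $R_1=D\Omega+2s\Omega$, and $\|R_1\|_{r_j}\le\epsilon_j$.

*Verification of assumption 1.* By Lemma 2.2 and $\Gamma(t)\ge e^{-ht/8}$, the contribution of $m_0$ to the sum is at most $C/\Lambda$. By $\Gamma(t)\ge r_0t^{-4}$ and $r_j\le r_i/4$, the contribution of $m_{i+1}-m_i$ is at most
$$\epsilon_i^{4/5}r_0^{-1}\sum_k|k|^5e^{-r_i|k|/4}\le C\epsilon_i^{4/5}r_i^{-8}.$$
The total is below $1/200$ for large $\Lambda$.

*Verification of assumption 2.* By Lemma 2.3, $|\rho(\lambda^2)-\hat\Omega(0)|\le\epsilon_j\le\Gamma(Q_j)/2$. Now use nonresonance.

Apply Lemma 5.1 with $f=-R/\Omega$, and set $m_{j+1}=m_j+\Omega F$. A direct computation gives
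$$\mathcal R(m_{j+1})=\Omega\big((D+2i\Omega)F-f\big)+R_1F+(\Omega F)^2 .$$
Here $\|\Omega-\lambda\|_{r_j}\le1$, $e^{K_jr_j/50}=\epsilon_j^{-0.08}$ and $e^{-K_jr_j/4}=\epsilon_j$. By (3.2),
$$\|\Omega F\|_{r_j/2}\le Cr_j^{-11}\epsilon_j^{0.92}\le\epsilon_j^{4/5},$$
$$\|\mathcal R(m_{j+1})\|_{r_j/4}\le Cr_j^{-2}\epsilon_j^{1.92}+\epsilon_j^{9/5}+\epsilon_j^{8/5}\le\epsilon_{j+1}.$$
Also $\|m_{j+1}-i\lambda\|_{r_{j+1}}\le C/\Lambda+\sum_i\epsilon_i^{4/5}\le1$. This proves part 1.

### 5.3 Measure estimate

Let $j$ be the first index for which $\lambda$ is resonant. Then $m_j$ exists, and $2\rho(\lambda^2)\in[2\Lambda-3,2\Lambda+5]$. We attach to $\lambda$ an interval $I$ containing $2\rho(\lambda^2)$.

If $Q_j=K_j$, take one of the at most $CK_j^2$ intervals with center $-\langle k,\omega\rangle$, $|k|\le K_j$, and radius $2\Gamma(K_j)$.

If $Q_j<K_j$, choose $k^*\in\mathcal S_j\subset\mathcal S_0$ with $|k^*|=Q_j$. Then $k_2^*\ne0$, and for $|k|\le K_j$,
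$$\operatorname{dist}\big(\langle k,\omega\rangle,\mathbb Z/k_2^*\big)\le K_j|\langle k^*,\omega\rangle|\le\Gamma(|k^*|).$$
Take an interval of radius $3\Gamma(|k^*|)$ centered in $\mathbb Z/k_2^*$. At most $C|k^*|$ of them can occur, and they depend only on $k^*$, not on $j$.

In both cases $\epsilon_j\le|I|$. By (2.2), the set of $\lambda$ attached to a given $I$ has diameter at most $C|I|$. The resonant set therefore has measure at most
$$C\sum_jK_j^2\Gamma(K_j)+C\sum_{k\in\mathcal S_0}|k|\Gamma(|k|)\le Cr_0+C\sum_{k\in\mathcal S_0}|k|e^{-h|k|/8}.$$
On $\mathcal S_0$ we have $|\langle k,\omega\rangle|\le r_0=e^{-h\Lambda/1250}$. This proves part 2. ∎

## 6 Proof of Propositions 3.2 and 3.3

### 6.1 The construction of long gaps

Let $n\to\infty$ along indices with $\ln\ln q_{n+1}\ge200hq_n$. Put
$$a=e^{-64hq_n},\qquad L=\lceil a^{-3}\rceil,\qquad\epsilon=e^{-3hL},\qquad y(\theta)=q_n\theta_2-p_n\theta_1,$$
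$$V_1=V_0+a\cos y,\qquad W=\sum_{L\le l\le L+a^{-2}}\cos l\theta_1,\qquad V=V_1+\epsilon W .$$
Then $\|V-V_0\|_h\to0$, $\|V_1\|_{32h}\le C$, $\|\partial_2V\|_\infty\le C$ and $1/q_{n+1}\le\epsilon^{10}$.

*The frozen operators.* The potential $V(\theta+\omega_nx)$ has period $2\pi q_n$, and its spectrum depends only on $y(\theta)$. Fix an index $l$ occurring in $W$, and work in $L^2(\mathbb R/4\pi q_n\mathbb Z)$. The free eigenvalue $l^2/4$ is double, with eigenfunctions $e^{\pm ilx/2}$ and projection $\Pi_0$. Its distance from the other free eigenvalues is at least $L/(3q_n)$.

Along the frozen line, $\Pi_0V_1\Pi_0=(\hat V_0(0)+a\cos y)\Pi_0$. So the two corresponding eigenvalues for $V_1$ are
$$l^2/4+\hat V_0(0)+a\cos y+O(q_n/L).$$
Their projection $\Pi$ satisfies $\|\Pi-\Pi_0\|=O(q_n/L)$. They are the endpoints of the gap with rotation number $l/2$. By (2.4), they differ by $O(e^{-16hL/5})=o(\epsilon)$.

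The operator $\Pi_0W\Pi_0$ has eigenvalues $\pm\frac12$ on the range of $\Pi_0$, and $\|W\|_\infty q_n/L\to0$. First-order perturbation theory, with error $O(\epsilon^2\|W\|_\infty^2)$, shows that for $V$ this gap has length $(1+o(1))\epsilon$. Its midpoint is continuous in $y$ and equals $l^2/4+\hat V_0(0)+a\cos y+o(a)$. Hence each
$$E\in I_l:=l^2/4+\hat V_0(0)+[-a/2,a/2]$$
is at distance at least $\epsilon/3$ from the frozen spectrum for some value $y=y_E$.

*The later approximations.* Let $m>n$ and $v(x)=V(\omega_mx)$. Suppose $E\in I_l$ is inside a band of $v$. Take the Bloch solution $\psi$ with $\operatorname{Im}(\bar\psi\psi')=1$. Then
$$[|\psi|^2]=2\rho'(E),\qquad[|\psi'|^2]=[(E-v)|\psi|^2]\le CL^2\rho'(E).$$
On every unit interval $\int|\psi|^2\ge c/L$. Indeed $|\psi\psi'|\ge1$, and $\|\psi'\|_{L^2}\le CL\|\psi\|_{L^2}$ there by the equation.

Call $x_0$ good if $y(\omega_mx_0)$ is within $\epsilon^2$ of $y_E$ modulo $2\pi$. Since $y(\omega_mx)$ is linear with nonzero slope, good points have density $\epsilon^2/\pi$. Put $\ell=\epsilon^{-8}$. On $|x-x_0|\le\ell$, the potential $v$ is within $C\epsilon^2$ of a frozen potential with $y=y_E$. For a standard cutoff $\chi$ adapted to this interval,
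$$\frac\epsilon4\|\chi\psi\|_{L^2}\le\|(H_v-E)\chi\psi\|_{L^2}\le\frac C\ell\Big(\int_{|x-x_0|\le\ell}|\psi|^2+|\psi'|^2\Big)^{1/2}.$$
Square this, use $\|\chi\psi\|_{L^2}^2\ge c\ell/L$, and average over $x_0$. We obtain
$$\rho'(E)\ge c\epsilon^4\ell^2L^{-3}=c\epsilon^{-12}L^{-3}.$$
Since $\rho\le CL$ on $\bigcup I_l$, the spectrum of $v$ meets $\bigcup I_l$ in a set of measure at most $CL^4\epsilon^{12}<1$. The intervals $I_l$ are disjoint, lie above $E_0$, and have total length at least $1/a$. So the gaps have total length at least $1/a-1$. Taking $n$ large proves Proposition 3.2. ∎

### 6.2 Estimates in a gap

We turn to Proposition 3.3. Call a quantity *moderate* if it is at most $e^{C\sqrt P}$, with $C=C(h,M)$.

Fix $\mathcal J$. Let $\mathcal U$ be the set of real $P$-periodic $H^2$ potentials within $e^{-\sqrt P}/100$ of $v$ in $L^\infty$, whose derivative has sup norm less than $(M+2)/h$. In Sections 6.2 and 6.3, $v$ denotes any element of $\mathcal U$. For open gaps put
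$$d_k=\operatorname{dist}(c_k,\Sigma),\qquad\mathsf M_{kj}=\int_{G_j}\frac{w'(E)}{E-c_k}\,dE .$$
Recall that $w'=-\gamma'$ on gaps. Thus $\mathsf M_{kk}>0$, and integration by parts gives $\mathsf M_{kj}<0$ for $j\ne k$.

**Lemma 6.1.** *For $k\in\mathcal J$, the quantities $1/w''(c_k)$, $1/\gamma_k$, $1/\int_{G_k}\gamma$, $1/d_k$ and $\mathsf M_{kk}$ are moderate. Moreover $\sum_l\gamma_l\le CP$.*

*Proof.* On $G_k$,
$$-\gamma''(E)=\frac1\pi\int\frac{d\rho(E')}{(E'-E)^2}\ge\frac cP .$$
So $\gamma(E)\ge c(2P)^{-1}(E-E_k^-)(E_k^+-E)$, which bounds the first three quantities.

On $G_k$ put $f=|\Delta|-2\ge(P\gamma)^2$. It vanishes at the endpoints and is maximal at $c_k$. We have $|G_k|\le2(M+1)$, and $|\Delta(z)|\le e^{CP}$ for $|z-c_k|\le8(M+1)$. Hence a Taylor polynomial of degree $O(P)$ approximates $f$ and $f'$ on $G_k$ within $e^{-P}$, which is negligible compared with $f(c_k)$. Markov's inequality for polynomials gives $\max_{G_k}|f'|\le CP^2f(c_k)/|G_k|$. Therefore $d_k\ge|G_k|/(CP^2)$.

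For $|E-c_k|\le d_k/2$ we have $|\gamma''|\le CPd_k^{-2}$. The rest of $G_k$ contributes at most $4\gamma_k/d_k$ to $\mathsf M_{kk}$. Since $\gamma\le C$ on $[E_0,\infty)$, $\mathsf M_{kk}$ is moderate.

Finally, Lemma 2.3 with $m=i\lambda+v/(2i\lambda)$ gives $\gamma(\lambda^2)\le C\lambda^{-2}$ for large $\lambda$. Since $c_l=\rho_l^2+O(1)$, we get $\sum_l\gamma_l\le CP$. ∎

**Lemma 6.2.** *For $j\in\mathcal J$, $|\phi_j(t)-\phi_j(0)-2\nu_jt|$ is moderate along the KdV flow, uniformly in $t$.*

*Proof.* By continuity and (P3), we may assume that $v$ is finite-gap. The positive harmonic function $\gamma=-\operatorname{Re}w$ on $\mathbb C\setminus\Sigma$ is at least $\gamma_j$ on the line $\operatorname{Re}z=c_j$, because $\operatorname{Im}w'>0$ in the upper half-plane. The maximum principle gives $\varpi_j\le\gamma/\gamma_j$ to the right of this line, and $1-\varpi_j\le\gamma/\gamma_j$ to its left. Thus $|A_{jl}|\le\gamma_l/\gamma_j$ for $l\ne j$. Also $|\pi A_{jj}(\phi)-\phi|\le\pi$. Now apply (P4) and Lemma 6.1. ∎

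### 6.3 Nondegeneracy of the frequency map

For $k\in\mathcal J$, with $g$ and $\mathcal G$ evaluated at $z=c_k$, define
$$X_k(x)=4g(x)\int_0^xg(y)\,dy-2\int_{\mathbb R}\operatorname{sgn}(x-y)\,\mathcal G(x,y)^2\,dy,\qquad Y_k=X_k' .$$
These functions are periodic, because $[g]=w'(c_k)=0$. They depend smoothly on $v$, because $w''(c_k)\ne0$.

**Lemma 6.3.** *The variation $\delta v=Y_k$ gives $\delta w=-w'/(z-c_k)$. If $\|v\|_{2h}\le M+1$, then $\|Y_k\|_{2h}$ is moderate.*

*Proof.* The operator
$$\mathcal L_z=\partial_x^3-4(v-z)\partial_x-2v'$$
is skew-symmetric and annihilates products of two solutions at energy $z$. The kernel $\operatorname{sgn}(x-y)\big(\mathcal G(x,y)^2-g(x)g(y)\big)$ is $C^1$ in $x$, and its second derivative jumps by $2$ at $x=y$. Hence $\mathcal L_{c_k}X_k=-4$.

Pair this identity with $g(\cdot;z)$, and use $\mathcal L_{c_k}g(\cdot;z)=4(c_k-z)\partial_xg(\cdot;z)$. The result is $[gY_k]=[g]/(z-c_k)$. By (P2), this is the first claim.

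By the spectral theorem and Lemma 6.1, $|g|$ and $\int\mathcal G^2dy$ are moderate at $c_k$. So $X_k$ is moderate on $\mathbb R$. By the differential equation and interpolation, so are $X_k'$ and $X_k''$. The equation can be written as
$$(X_k''-2vX_k)'=(2v-4c_k)X_k'-4 .$$
This is a first-order system for $(X_k,X_k',X_k''-2vX_k)$, with coefficients $O(\sqrt P)$ on the strip. Gronwall's inequality along vertical segments finishes the proof. ∎

The same system shows that $Y_k$ is a smooth vector field, both in $H^2$ and in the space of periodic analytic functions with norm $\|\cdot\|_{2h}$.

**Lemma 6.4.** *The matrix $\mathsf T=\big(d\nu_j(Y_k)\big)_{j,k\in\mathcal J}$ is invertible, and the norm of its inverse is moderate.*

*Proof.* By continuity we may assume that $v$ has finitely many open gaps, say $N$. Sums below run over these gaps. Fix real numbers $s_k$, with $s_k=0$ for $k\notin\mathcal J$. Move $v$ along the vector field $\sum s_kY_k$, and denote the derivative by $\delta$. By Lemma 6.3,
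$$\delta w=-fw',\qquad\delta\Delta=-f\Delta',\qquad f(z)=\sum_k\frac{s_k}{z-c_k}.$$
The zeros of $\Delta^2-4$ are transported by $f$ with their multiplicities. So closed gaps stay closed, and $\eta$ varies smoothly.

*Two identities.* Consider $\Psi=\delta\eta\,w'-\delta w\,\eta'$. It is real on the bands and below $E_0$, and $\operatorname{Im}\Psi=\delta\nu_j\,w'$ on $G_j$. At a branch point $E$, the terms in $(z-E)^{-1}$ cancel, so $\Psi=O(|z-E|^{-1/2})$. At infinity $\Psi=O(1/z)$. Cauchy's formula gives
$$\Psi(z)=\frac1\pi\sum_j\delta\nu_j\int_{G_j}\frac{w'(E)}{E-z}\,dE .$$
Evaluating at $c_k$, where $w'=0$ and $\delta w=-s_kw''(c_k)$, we find
$$\pi s_kw''(c_k)\eta'(c_k)=\sum_j\mathsf M_{kj}\,\delta\nu_j .\tag{6.1}$$
The same argument applies to $ww'+\frac12$, whose imaginary part on $G_j$ is $\rho_jw'$. It gives
$$\rho_k\mathsf M_{kk}-\sum_{j\ne k}\rho_j|\mathsf M_{kj}|=\frac\pi2 .\tag{6.2}$$

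Thus (6.1) is a strictly diagonally dominant system for $x_j=\delta\nu_j/\rho_j$. Its left side vanishes for $k\notin\mathcal J$, so $\max_j|x_j|$ is attained on $\mathcal J$. Consequently
$$\pi|s_k|\,|w''(c_k)\eta'(c_k)|\le2\rho_k\mathsf M_{kk}\max_{j\in\mathcal J}|x_j| .\tag{6.3}$$

*A lower bound for $|\eta'(c_k)|$.* We first use an argument from [DLVY, §4]. The rational function $\chi=\eta'/w'$ equals $12z+O(1)$ at infinity. For real $\tau$, the function $\eta'-\tau w'$ has zero integral over each gap. Its numerator, of degree $N+1$, thus has $N$ distinct real zeros, and so only real zeros. Hence $\chi$ takes no real value in the upper half-plane, and
$$\chi(z)=12z+\text{const}+\sum_l\frac{\beta_l}{c_l-z},\qquad\beta_l\ge0 .$$
Put $\chi_k=\chi-\beta_k/(c_k-z)$. Then $\chi_k'\ge12$ on $G_k$, and
$$0=\int_{G_k}w'\chi=-\beta_k\mathsf M_{kk}+\int_{G_k}\gamma\,\chi_k' .$$
Therefore
$$|\eta'(c_k)|=\beta_kw''(c_k)\ge\frac{12\,w''(c_k)}{\mathsf M_{kk}}\int_{G_k}\gamma .$$
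Insert this into (6.3). By Lemma 6.1 and $\rho_j\ge\pi/P$, we get
$$\max_k|s_k|\le e^{C\sqrt P}\max_{j\in\mathcal J}|\delta\nu_j| .$$
Since $\mathsf T$ is a square matrix, the lemma follows. ∎

### 6.4 The construction of $\tilde v$

Let $r=\epsilon e^{-C_1\sqrt P}$, with $C_1=C_1(h,M)$ large. For $\xi\in[-r,r]^{\mathcal J}$, solve
$$\partial_\tau v_\tau=\sum_{k\in\mathcal J}\big(\mathsf T(v_\tau)^{-1}\xi\big)_kY_k(v_\tau),\qquad v_0=v .$$
By Lemmas 6.3 and 6.4, the solution exists for $0\le\tau\le1$ and satisfies $\|v_\tau-v\|_{2h}\le\epsilon$. Its endpoint $v^\xi$ is continuous in $\xi$, and
$$\nu_j(v^\xi)=\nu_j(v)+\xi_j\qquad(j\in\mathcal J).$$

Let $\phi_j(\xi,t)$ be continuous real lifts of the angles of the KdV evolution of $v^\xi$. Since $\epsilon\ll e^{-\sqrt P}$, (P1) shows that $\sin^2(\phi_j(\xi,0)/2)$ varies by less than $\frac12$ on the cube. So $|\phi_j(\xi,0)-\phi_j(0,0)|\le2\pi$.

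Choose $\phi_j^*\in2\pi\mathbb Z$ nearest to $\phi_j(0,0)+2\nu_j(v)T$. By Lemma 6.2,
$$|\phi_j(\xi,T)-\phi_j^*-2T\xi_j|\le e^{C_2\sqrt P}.$$
For $C_0>C_1+C_2$ we have $2Tr>e^{C_2\sqrt P}$. Then $\phi_j(\xi,T)-\phi_j^*$ has the sign of $\xi_j$ on the faces $\xi_j=\pm r$. By the Poincaré–Miranda theorem, there is $\xi$ with $\phi_j(\xi,T)=\phi_j^*$ for all $j\in\mathcal J$. This means $\mu_j=E_j^-$, and $\tilde v=v^\xi$ proves Proposition 3.3. ∎

## Appendix: Proof of Lemmas 2.4 and 2.5

*Proof of Lemma 2.4.* The operator $D^3$ is skew-adjoint and commutes with all derivatives. So the energy method for symmetric hyperbolic systems [Ka] applies. It gives existence, uniqueness, continuous dependence, and
$$\frac d{dt}\|U\|_{H^s}\le C_s\|\nabla U\|_\infty\|U\|_{H^s}.$$
Suppose $T_+<\infty$ and every $D^jU$ is bounded. It suffices to bound $\nabla U$.

On each line $\theta+\omega x$, the function $f=\partial_iU$ solves
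$$f_t+f_{xxx}=6(uf)_x,$$
where all $x$-derivatives of $u$ are bounded uniformly in $\theta$ and $t$. For Schwartz data, this linear equation has a Schwartz solution. For $j=1,2$, the function $x^jf$ solves the same equation with a source built from $\partial_x^2(x^{j-1}f)$, $ux^{j-1}f$ and, if $j=2$, $f_x$. Energy estimates therefore show that
$$\mathcal N=\|f\|_{H^5}+\|xf\|_{H^3}+\|x^2f\|_{H^1}$$
grows at most exponentially. Thus $|f(x,t)|\le C\mathcal N(0)/(1+x^2)$ for $t<T_+$.

Split the actual datum by a partition of unity made of integer translates. Apply this bound, translated, to each piece, and sum. We obtain a solution bounded uniformly in $\theta$ and $t<T_+$. It equals $\partial_iU$, since pairing with Schwartz solutions of the adjoint equation shows that bounded solutions are unique. So $\nabla U$ is bounded, a contradiction. ∎

*Proof of Lemma 2.5.* Let $D_*=\partial_1+(p/q)\partial_2$. On each line, $U^*$ is a solution of KdV with period $2\pi q$. By (2.4), the set $[-M,\infty)\setminus\Sigma$ has moments at most $C_nq$. Lemma 2.1 and isospectrality give $\|D_*^bU^*\|_\infty\le q^{C_b}$. So $U^*$ is global by Lemma 2.4.

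For $a\ge1$, the functions $Z_a=\partial_2^aU^*$ satisfy
$$\partial_tZ_a+D_*^3Z_a=6D_*(U^*Z_a)+3D_*\sum_{0<i<a}\binom aiZ_iZ_{a-i}.$$
Energy estimates on each closed line and induction on $a$ give
$$\|D_*^bZ_a\|_\infty\le R:=\exp(q^{C_1}T)\qquad(a+b\le7,\ 0\le t\le T).$$

Put $\delta=\alpha-p/q$, so that $D=D_*+\delta\partial_2$. We may assume $|\delta|R\le1$. The difference $W=U-U^*$ solves
$$W_t+D^3W=6D(U^*W)+6WDW+\mathcal E,\qquad\|\mathcal E\|_{H^3}\le C|\delta|R^2 .$$
Use the norm
$$\mathcal N^2=\sum_{a+b\le3}\|(R^{-1}\partial_2)^aD_*^bW\|_{L^2}^2 .$$
The derivatives of $U^*$ of order at most four in $R^{-1}\partial_2$ and $D_*$ are bounded by $q^{C_2}$. Also $\|W\|_{C^1}\le C\|W\|_{H^3}\le CR^3\mathcal N$. After the usual integration by parts in the top-order terms,
$$\dot{\mathcal N}\le Cq^{C_2}\mathcal N+CR^9\mathcal N^2+C|\delta|R^2,\qquad\mathcal N(0)=0 .$$
As long as $\mathcal N\le R^{-9}$, Gronwall's inequality gives $\mathcal N\le C|\delta|R^2T\exp(Cq^{C_2}T)$. This is below $R^{-10}$ if the constant in the hypothesis is large enough. Hence $\|W\|_{C^1}\le1$ persists, and $U$ exists on $[0,T]$. ∎
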